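\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introproblem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\widehat H}
\newcommand{\one}{\mathbf 1}
\newcommand{\NA}{\operatorname{NA}}
\newcommand{\QNA}{\operatorname{QNA}}
\newcommand{\QS}[1]{\textup{(QS$_{#1}$)}}
\newcommand{\nn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
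\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Every adjoint attains its norm]{A Banach space on which the adjoint of every operator attains its norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dantas, Jung and Mart\'in proved that every operator on $c_0$ or on $\ell_1$ has a norm-attaining second adjoint, and asked whether the first adjoint can suffice on some infinite-dimensional Banach space. We answer this question affirmatively. Our space has the Schur property, its dual has the bounded approximation property, and each operator on it is of the form $\lambda\id+K$, with $K$ compact, and has norm $|\lambda|+\|K\|$. The construction takes place in ZFC and gives examples of density continuum as well as of arbitrarily large density. We also show that the first adjoint cannot be replaced by quasi-norm attainment on any non-reflexive space.
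\end{abstract}

\maketitle

\section{Introduction}

James' theorem tells us exactly on which Banach spaces all functionals attain their norms. For operators, it is not even known whether the analogous property can occur in infinite dimensions.

We work with \emph{real} Banach spaces. Let $\LL(X,Y)$ be the space of bounded linear operators from $X$ into $Y$, and let $\NA(X,Y)$ be the set of those which attain their norms. An operator $T$ belongs to $\NA_1(X,Y)$ if $T^*$ attains its norm, and to $\NA_2(X,Y)$ if $T^{**}$ does. It is \emph{quasi-norm-attaining}, written $T\in\QNA(X,Y)$, if $\overline{T(B_X)}$ contains a vector of norm $\|T\|$. These classes are nested \cite[Section 2]{DJM}:
\begin{equation}\label{eq:chain}
\NA(X,Y)\subseteq\QNA(X,Y)\subseteq\NA_1(X,Y)\subseteq\NA_2(X,Y).
\end{equation}
The question mentioned above is due to Ostrovskii.

\begin{introproblem}\label{P1}
Can $\NA(X,X)=\LL(X,X)$ hold with $X$ infinite-dimensional?
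\end{introproblem}

A solution would have to be separable and reflexive, and would fail the compact approximation property; see \cite{DJM} for the history. Dantas, Jung and Mart\'in \cite{DJM} considered the same question further along the chain \eqref{eq:chain}. Their main theorem states that $\NA_2(X,X)=\LL(X,X)$ for $X=c_0$ and for $X=\ell_1$. They showed that both spaces carry operators outside $\NA_1$, and left the following open \cite[Problem 2]{DJM}.

\begin{introproblem}\label{P2}
Can $\NA_1(X,X)=\LL(X,X)$ hold with $X$ infinite-dimensional?
\end{introproblem}

They also found an obstruction of Holub--Mujica type: the equality fails whenever $X^*$ is infinite-dimensional, separable and has the bounded approximation property \cite[Theorem C(i)]{DJM}.

\subsection{Main results and organization}

\subsubsection{Norm-attaining first adjoints}
Our main result solves Problem~\ref{P2}. Its hypothesis is satisfied by $\mu=\aleph_0$ and by every strong limit cardinal of countable cofinality.

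\begin{introthm}\label{thm:A}
Let $\mu$ be an infinite cardinal with $\mu^{\aleph_0}=2^\mu$. There is a Banach space $X$ of density $2^\mu$ with the following properties.
\begin{enumerate}[(i)]
\item $\NA_1(X,X)=\LL(X,X)$.
\item Every $T\in\LL(X,X)$ can be written as $T=\lambda\id+K$ with $\lambda\in\R$ and $K$ compact, and then $\|T\|=|\lambda|+\|K\|$.
\item $X$ has the Schur property and $X^*$ has the bounded approximation property.
\end{enumerate}
\end{introthm}

By (iii), separability cannot be removed from \cite[Theorem C(i)]{DJM}. The first space with the scalar-plus-compact property in (ii) was the separable space of Argyros and Haydon \cite{AH}. We know of no earlier nonseparable one; on the nonseparable space of Shelah and Stepr\=ans \cite{SS}, operators are scalar up to an operator of separable range. Property (ii) forces every projection to have finite rank or finite corank. Hence \emph{there are indecomposable Banach spaces of arbitrarily large density in ZFC}. Koszmider, Shelah and \'Swi\k{e}tek \cite{KSS} obtained such spaces, of the form $C(K)$, under the generalized continuum hypothesis, and asked whether that hypothesis can be dropped.

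Sections~\ref{sec:tools} and~\ref{sec:blocks} prepare the construction. In Section~\ref{sec:few} we obtain a space with few operators, and in Section~\ref{sec:norm} we renorm it to get Theorem~\ref{thm:A}.

\subsubsection{Optimality}
We do not solve Problem~\ref{P1}, nor do we know whether Problem~\ref{P2} has a separable solution. However, Section~\ref{sec:QNA} shows that $\NA_1$ is the smallest class in \eqref{eq:chain} which can exhaust the operators on a non-reflexive space.

\begin{introthm}\label{thm:B}
If $\QNA(X,X)=\LL(X,X)$, then $X$ is reflexive and $\NA(X,X)=\LL(X,X)$.
\end{introthm}

\subsubsection{Sources of the method}
To eliminate an operator, we impose one of two relations, chosen so that the operator cannot respect it. This device comes from the realization of endomorphism rings of modules \cite{CG}; transfinite elimination of operators on $C(K)$-spaces is due to Koszmider \cite{K}. Gluing along operators of small norm in order to preserve the Schur property is an idea of Bourgain and Pisier \cite{BP}, extended to nonseparable spaces in \cite{LA}. We implement it through a variant of the quantitative Schur property of \cite{KS} and its stability under small changes of a subspace, in the spirit of \cite{O}. Definition~\ref{def:control} abstracts a feature of iterated push-outs; compare \cite{AB}. The first Schur space with the Daugavet property appears in \cite{KW}, and the elementary step in our tree space is essentially the finite-dimensional extension used in \cite[Section 2]{H}.

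\subsection{Further notation}
We write $\ell_1(I;Y_i)$ for the $\ell_1$-sum of a family $(Y_i)_{i\in I}$. If $x$ lies in this sum and $\Delta\subseteq I$, then $x\one_\Delta$ is the part of $x$ supported on $\Delta$. For $y\in Y_i$, the element whose only nonzero coordinate is $y$ is denoted by $y\one_i$. Throughout, $\mu$ is as in Theorem~\ref{thm:A} and
\[
\kappa:=2^\mu=\mu^{\aleph_0},\qquad \eta:=10^{-3}.
\]
Note that $\mu<\kappa$ and $\kappa^\mu=\kappa$. We let $C:=C(\{-1,1\}^\N)$, and we let $E\subseteq C$ be the closed span of the coordinate functions $(e_n)$, which are isometrically equivalent to the basis of $\ell_1$.

\section{Two stability tools}\label{sec:tools}

The first tool will preserve the Schur property, and the second will allow us to modify functionals without increasing their norms.

\subsection{A quantitative Schur property}
For a bounded sequence $(x_k)$ in a Banach space $Y$, put
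\[
\beta(x_k):=\sup_{f\in B_{Y^*}}\limsup_k|f(x_k)|,\qquad
\chi(x_k):=\inf_F\limsup_k\dist(x_k,F),
\]
where $F$ runs over the finite-dimensional subspaces of $Y$. For $c\geq1$, we say that $Y$ has \QS{c} if $\limsup_k\|x_k\|\leq c\,\beta(x_k)$ for every bounded sequence. This implies the Schur property. If $Y_1$ has \QS{c_1} and $Y_2$ has \QS{c_2}, then clearly $Y_1\oplus_1Y_2$ has \QS{c_1+c_2}.

\begin{lemma}\label{lem:hump}
Let $(x_k)$ be a bounded sequence in $Y$.
\begin{enumerate}[(a)]
\item $\limsup_k\|x_k\|\leq\beta(x_k)+2\chi(x_k)$.
\item If $Y=\ell_1(I;Y_i)$, then $\inf_\Delta\limsup_k\|x_k\one_{I\setminus\Delta}\|\leq\beta(x_k)$, where $\Delta$ runs over the finite subsets of $I$.
\end{enumerate}
In particular, every $\ell_1$-sum of finite-dimensional spaces has \QS{3}.
\end{lemma}

\begin{proof}
(a) Given $a>\chi(x_k)$, write $x_k=r_k+s_k$ with $(r_k)$ in a finite-dimensional subspace and $\limsup\|s_k\|<a$. By compactness, $\limsup\|r_k\|=\beta(r_k)\leq\beta(x_k)+a$.

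(b) Suppose that the infimum exceeds $a\geq0$. Choose $k_1<k_2<\cdots$ and finite sets $\varnothing=\Delta_0\subseteq\Delta_1\subseteq\cdots$ with
\[
\|x_{k_i}\one_{\Delta_i\setminus\Delta_{i-1}}\|>a,\qquad \|x_{k_i}\one_{I\setminus\Delta_i}\|<1/i.
\]
Define $f\in B_{Y^*}$ block by block. On $\Delta_i\setminus\Delta_{i-1}$, take a functional norming the corresponding part of $x_{k_i}$, and change its sign if $f(x_{k_i}\one_{\Delta_{i-1}})<0$. Then $|f(x_{k_i})|>a-1/i$ for every $i$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $M_1$ be a closed subspace of $Y$ such that $Y/M_1$ has \QS{c}.
\begin{enumerate}[(a)]
\item Let $M_2\subseteq Y$ be a closed subspace and let $\delta\leq1/(8c)$. If
\[
\dist(m,M_2)\leq\delta\|m\|\quad(m\in M_1),\qquad
\dist(f,M_2^\perp)\leq\delta\|f\|\quad(f\in M_1^\perp),
\]
then $Y/M_2$ has \QS{2c}.
\item If $U\in\LL(M_1,Y)$ and $\|U\|\leq1/(16c)$, then $(\id-U)(M_1)$ is closed and the quotient of $Y$ by this subspace has \QS{2c}.
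\end{enumerate}
\end{lemma}

\begin{proof}
(a) By scaling and passing to a subsequence, it suffices to consider $(x_k)\subseteq Y/M_2$ with $\|x_k\|\to1$. Take representatives $y_k\in Y$ with $\|y_k\|\to1$. If $m\in M_1$ and $\|y_k-m\|\leq\|y_k\|$, then $\|m\|\leq2\|y_k\|$, and so $\|x_k\|\leq\|y_k-m\|+2\delta\|y_k\|$. Therefore $\liminf\dist(y_k,M_1)\geq1-2\delta$. Every $f\in B_{M_1^\perp}$ is within $\delta$ of an element of $(1+\delta)B_{M_2^\perp}$. Hence
\[
\frac{1-2\delta}{c}\leq\beta(y_k+M_1)\leq(1+\delta)\beta(x_k)+\delta,
\]
which gives $\beta(x_k)\geq5/(9c)\geq1/(2c)$.

(b) Since $\|m-Um\|\geq\|m\|/2$, the subspace $M_2:=(\id-U)(M_1)$ is closed. For $f\in M_1^\perp$ we have $\dist(f,M_2^\perp)=\|f|_{M_2}\|\leq2\|U\|\|f\|$. Thus (a) applies with $\delta=2\|U\|$.
\end{proof}

\subsection{Controlled extension of functionals}

\begin{definition}\label{def:control}
Let $L$ be a closed subspace of $Y$. A subspace $L_0\subseteq L$ \emph{controls} a subspace $S\subseteq Y$ if, whenever $f\in B_{Y^*}$ and $h\in B_{L^*}$ agree on $L_0$, there is $g\in B_{Y^*}$ with $g|_L=h$ and $g|_S=f|_S$. We write $L\preceq Y$ if every separable subspace of $Y$ is controlled by a separable subspace of $L$.
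\end{definition}

Two successive extensions show that $\preceq$ is transitive. Control is preserved when $L_0$ is enlarged. Moreover, by taking a weak$^*$ cluster point of extensions, we see that
\begin{equation}\label{eq:union}
\text{if $L_0$ controls each of $S_1\subseteq S_2\subseteq\cdots$, then it controls $\overline{\textstyle\bigcup_nS_n}$.}
\end{equation}

\section{The building blocks}\label{sec:blocks}

We introduce a tree space $W$, responsible for norm attainment, and a branch space $G$, responsible for the scarcity of operators. We then place both inside an $\LL_\infty$-space. This last step is needed only for the approximation property.

\subsection{The tree space}
Let $\Sigma:=\{(\alpha,m,k)\colon\alpha<\omega_1,\ m\in\N,\ 1\leq k\leq m\}$ and $\TT:=\kappa\times\Sigma^{<\omega}$. We regard $\TT$ as a union of $\kappa$ trees, with roots $(\gamma,\varnothing)$, ordered by extension. For fixed $s\in\TT$, $\alpha$ and $m$, the set $\{s^\frown(\alpha,m,k)\colon1\leq k\leq m\}$ is called a \emph{group at $s$}. So the children of every node are divided into groups, with uncountably many groups of each finite size.

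A function on $\TT$ \emph{jumps} at a node if its values at that node and at its parent differ. Let $\DD$ be the set of functions $h\colon\TT\to[-1,1]$ which vanish at the roots and jump at most once in each group. Define $w_t\in\ell_\infty(\DD)$ by $w_t(h):=h(t)$. For $A\subseteq\TT$, let $W_A$ be the closed span of $\{w_t\colon t\in A\}$, and put $W:=W_\TT$. Then $\|w_t\|\leq1$, $w_t=0$ when $t$ is a root, and $W$ has density $\kappa$. If $t_1,\dots,t_m$ form a group at $s$, then
\begin{equation}\label{eq:average}
\Big\|w_s-\frac1m\sum_{k=1}^mw_{t_k}\Big\|\leq\frac2m.
\end{equation}
We identify $f\in W^*$ with the function $t\mapsto f(w_t)$. As $\DD$ is symmetric and norming, $B_{W^*}$ is the pointwise closed convex hull of $\DD$.

Call $A\subseteq\TT$ \emph{full} if it contains the parent and the whole group of each of its non-root nodes. Every finite (countable) set lies in a finite (countable) full set. Given a full set $A$, let $r(t)$ be the last node on the path from the root to $t$ which belongs to $A$ or is a root.

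\begin{lemma}\label{lem:tree}
\begin{enumerate}[(a)]
\item $W$ has \QS{5}.
\item Let $A$ be full, let $t_1,t_2,\dots\notin A$ lie in distinct groups and have their parents in $A$, and let $a_n\in[-1,1]$. For every $f\in B_{W^*}$, the formula
\[
h(t):=\begin{cases}a_n&\text{if }t\geq t_n,\\ f(r(t))&\text{if $t\not\geq t_n$ for all $n$}\end{cases}
\]
defines an element of $B_{W^*}$ which agrees with $f$ on $W_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:hump}(a), it is enough to show that $\chi(x_k)>2a>0$ implies $\beta(x_k)\geq a$. We may assume that each $x_k=\sum_tx_k(t)w_t$ is a finite sum.

Let $A$ be finite and full, and let $f\in\DD$. There are arbitrarily large $k$ with $\dist(x_k,W_A)>2a$. For such $k$, since $\sum_tx_k(t)w_{r(t)}\in W_A$, some $h\in\DD$ satisfies
\[
\sum_tx_k(t)\big(h(t)-h(r(t))\big)>2a.
\]
Define
\[
g_\pm(t):=\begin{cases}f(r(t))&\text{if $h$ is constant on the path from $r(t)$ to $t$},\\
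\pm\frac12\big(h(t)-h(r(t))\big)&\text{otherwise.}\end{cases}
\]
These functions agree with $f$ on $A$ and at the roots, and outside $A$ they can jump only where $h$ does. Each group is contained in $A$ or disjoint from it, so $g_\pm\in\DD$. Also $g_+(t)-g_-(t)=h(t)-h(r(t))$ for all $t$, so one of $|g_\pm(x_k)|$ exceeds $a$.

Iterating, we obtain $k_1<k_2<\cdots$, finite full sets $A_1\subseteq A_2\subseteq\cdots$ and $f_i\in\DD$ such that $x_{k_i}\in W_{A_i}$, $|f_i(x_{k_i})|>a$ and $f_{i+1}=f_i$ on $A_i$. Any weak$^*$ cluster point of $(f_i)$ shows that $\beta(x_k)\geq a$.

(b) The sets $\{t\colon t\geq t_n\}$ are pairwise disjoint and do not meet $A$. Outside $A$, the function $h$ can jump only at the nodes $t_n$. Hence $f\in\DD$ implies $h\in\DD$. The map $f\mapsto h$ is affine and pointwise continuous, so it also preserves $B_{W^*}$.
\end{proof}

\subsection{The branch space}
Let $Q:=C/E$, and fix finite-dimensional subspaces $Q_1\subseteq Q_2\subseteq\cdots$ with dense union in $Q$. Put $\Gamma:=\mu^\N$, a set of cardinality $\kappa$, and write $b|n$ for the first $n$ terms of $b\in\Gamma$. Let $\Theta$ be the set of families $\theta=(\theta_b)_{b\in\Gamma}$ in $B_{Q^*}$ such that $\theta_b$ and $\theta_{b'}$ agree on $Q_n$ whenever $b|n=b'|n$. Consider the contraction
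\[
\Xi\colon\ell_1(\Gamma;Q)\to\ell_\infty(\Theta),\qquad(\Xi\zeta)(\theta):=\sum_b\theta_b(\zeta(b)).
\]
For $x\in Q_n$, the vector $\Xi(x\one_b)$ depends only on $x$ and $b|n$. The closure $P$ of the range of $\Xi$ therefore has density at most $\mu$, and we fix a surjective contraction $\sigma\colon\ell_1(\mu)\to P$.

If $\Delta\subseteq\Gamma$ is finite and the sequences $b|n$, $b\in\Delta$, are distinct, then
\begin{equation}\label{eq:branches}
\|\Xi(\zeta\one_\Delta)\|\geq\sum_{b\in\Delta}\dist(\zeta(b),Q_n).
\end{equation}
Indeed, for $b\in\Delta$ take $f_b\in B_{Q_n^\perp}$ with $f_b(\zeta(b))=\dist(\zeta(b),Q_n)$. Put $\theta_{b'}:=f_b$ if $b'|n=b|n$ for some $b\in\Delta$, and $\theta_{b'}:=0$ otherwise. Then $\theta\in\Theta$, and evaluation at $\theta$ gives \eqref{eq:branches}.

Let $\pi\colon\ell_1(\Gamma;C)\to\ell_1(\Gamma;Q)$ be the coordinatewise quotient map, and define
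\[
G:=\{(y,\xi)\in\ell_1(\mu)\oplus_1\ell_1(\Gamma;C)\colon\sigma y=\Xi\pi\xi\}.
\]
We shall use the following subspaces of $G$:
\[
M:=\{0\}\times\ell_1(\Gamma;E),\qquad Z:=\ker\sigma\times\{0\},\qquad
G_b:=\{(y,\xi)\in G\colon\xi=\xi\one_{\{b\}}\}.
\]
Define also $i_b\colon E\to G_b$ by $i_be:=(0,e\one_b)$, and $\rho_b\colon G_b\to C$ by $\rho_b(y,\xi):=\xi(b)$. Each $G_b$ has density at most $\mu$, and
\begin{equation}\label{eq:cell}
\rho_b\text{ is onto},\qquad\ker\rho_b=Z,\qquad\rho_bi_be=e\quad(e\in E).
\end{equation}
The point of the construction is that all $\kappa$ maps $\rho_b$ have the same small kernel, and yet the following holds.

\begin{lemma}\label{lem:branch}
$G/M$ has \QS{14}.
\end{lemma}

\begin{proof}
The space $G/M$ is isometric to $\{(y,\zeta)\in\ell_1(\mu)\oplus_1\ell_1(\Gamma;Q)\colon\sigma y=\Xi\zeta\}$. Let $(y_k,\zeta_k)$ be a bounded sequence in it, and put $\beta:=\beta\big((y_k,\zeta_k)\big)$. Then $\beta(y_k)\leq\beta$ and $\beta(\zeta_k)\leq\beta$. By Lemma~\ref{lem:hump}, $\limsup\|y_k\|\leq3\beta$, and for each $\varepsilon>0$ there is a finite $\Delta$ with $\limsup\|\zeta_k\one_{\Gamma\setminus\Delta}\|\leq\beta+\varepsilon$. For $n$ as in \eqref{eq:branches},
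\[
\sum_{b\in\Delta}\dist(\zeta_k(b),Q_n)\leq\|\Xi(\zeta_k\one_\Delta)\|\leq\|y_k\|+\|\zeta_k\one_{\Gamma\setminus\Delta}\|.
\]
Thus $\limsup\dist(\zeta_k,\ell_1(\Delta;Q_n))\leq5\beta+2\varepsilon$. So $\chi(\zeta_k)\leq5\beta$, and Lemma~\ref{lem:hump}(a) gives $\limsup\|\zeta_k\|\leq11\beta$.
\end{proof}

\subsection{The ambient space}
Put
\[
H:=G\oplus_1W\oplus_1E\oplus_1E,
\]
and let $z,z'\colon E\to H$ be the inclusions of the last two summands. The space $H$ has cardinality $\kappa$. We enlarge it by the method of \cite{BP}.

\begin{lemma}\label{lem:ambient}
There is an $\LL_\infty$-space $\HH$ of cardinality $\kappa$, containing $H$ isometrically, such that
\begin{enumerate}[(a)]
\item $\HH/M$ and $\HH/(M\oplus_1z(E))$ have \QS{56};
\item $M\oplus_1W\preceq\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_0:=H$. Given $H_n$, let $(C_j,F_j,a_j)_{j\in J_n}$ list all triples in which $C_j$ is some $\ell_\infty^m$, $F_j$ is a subspace of $C_j$, and $a_j\in\LL(F_j,H_n)$ has norm at most $\eta$. Let $H_{n+1}$ be the quotient of $H_n\oplus_1\ell_1(J_n;C_j)$ by the closed span of the vectors $(-a_jx,x\one_j)$, $x\in F_j$. Its dual consists of the bounded families
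\begin{equation}\label{eq:dual}
(f,(f_j)_{j\in J_n}),\qquad f\in H_n^*,\quad f_j\in C_j^*,\quad f_j|_{F_j}=fa_j,
\end{equation}
with the supremum norm. By the Hahn--Banach theorem, $H_n$ embeds isometrically in $H_{n+1}$. Let $\HH$ be the completion of $\bigcup_nH_n$; it has cardinality $\kappa$. The inclusion into $\HH$ of any finite-dimensional subspace of any $H_n$ factors through some $\ell_\infty^m$ with constant at most $2/\eta$. Hence $\HH$ is an $\LL_\infty$-space \cite{LR}.

(a) Let $M_0$ be $M$ or $M\oplus_1z(E)$. By Lemmas~\ref{lem:hump}, \ref{lem:tree} and~\ref{lem:branch}, $H/M_0$ has \QS{25}. Let $J$ be the disjoint union of the $J_n$, and put $Y:=H\oplus_1\ell_1(J;C_j)$. By \eqref{eq:dual}, the natural map $\tau\colon Y\to\HH$ has an isometric adjoint, so it is a metric quotient map. Set
\[
M_1:=M_0\oplus_1\ell_1(J;F_j),\qquad M_2:=\tau^{-1}(M_0).
\]
Then $Y/M_1$ has \QS{28} and $Y/M_2$ is isometric to $\HH/M_0$. For $m=(m_0,(x_j))\in M_1$,
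\[
\dist(m,M_2)=\dist(\tau m,M_0)\leq\Big\|\sum_ja_jx_j\Big\|\leq\eta\|m\|.
\]
Now let $f=(f_0,(f_j))\in B_{M_1^\perp}$. We construct $f'\in\HH^*$ with $\|f'\|\leq2$, starting from $f'|_H:=f_0$. If $f'$ is defined on $H_n$ and $j\in J_n$, let $f'_j$ be the sum of $f_j$ and a norm-preserving extension of $f'a_j$ to $C_j$. As $f_j$ vanishes on $F_j$, condition \eqref{eq:dual} holds, and $\|f_j'\|\leq1+2\eta\leq2$. We obtain $f'\tau\in M_2^\perp$ and $\|f'\tau-f\|\leq2\eta$. Lemma~\ref{lem:gap}(a) applies with $c=28$ and $\delta=2\eta$.

(b) Let $S\subseteq H$ be separable. The $\ell_1(\Gamma;C)$-components of its elements are supported on one countable set $\Delta$, and their $W$-components lie in one separable subspace $W_0$. We claim that $\ell_1(\Delta;E)\oplus_1W_0$ controls $S$. Given $f$ and $h$ as in Definition~\ref{def:control}, extend $f$ with the same norm to
\[
\ell_1(\mu)\oplus_1\ell_1(\Gamma;C)\oplus_1W\oplus_1E\oplus_1E.
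\]
Replace its $W$-component by $h|_W$ and, for $b\notin\Delta$, replace its $b$-th component by a norm-preserving extension of $hi_b$ to $C$. Restricting to $H$ gives the required $g$. Thus $M\oplus_1W\preceq H$.

Similarly, a separable $S\subseteq H_{n+1}$ lies in the closed span of a separable $S'\subseteq H_n$ and the images of $C_j$ for $j$ in a countable set $\Delta\subseteq J_n$. The span of $S'$ and the spaces $a_j(F_j)$, $j\in\Delta$, controls $S$: in \eqref{eq:dual}, replace the first component by $h$, keep $f_j$ for $j\in\Delta$, and use a norm-preserving extension of $ha_j$ for $j\notin\Delta$. So $H_n\preceq H_{n+1}$, and by transitivity $M\oplus_1W\preceq H_n$ for all $n$. Finally, a separable subspace of $\HH$ lies in the closure of an increasing union of separable spaces $S_n\subseteq H_n$. The Hahn--Banach theorem and \eqref{eq:union} complete the proof.
\end{proof}

\section{A Schur space with few operators}\label{sec:few}

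An \emph{assignment} is a function $p$ from a subset of $\Gamma$ into $\eta B_{\LL(E,\HH)}$. It is \emph{total} if its domain is $\Gamma$. A total assignment $(u_b)_{b\in\Gamma}$ defines an operator $U\colon M\to\HH$ by $Ui_b:=u_b$, and $\|U\|\leq\eta$. We put
\[
N:=(\id-U)(M),\qquad X:=\HH/N,
\]
and denote the quotient map by $q$. Thus $qi_b=qu_b$ for every $b$. The goal of this section is the following result.

\begin{theorem}\label{thm:few}
There is a total assignment for which every operator on $X$ is a compact perturbation of a multiple of the identity.
\end{theorem}

We first record the properties which do not depend on the assignment.

\begin{lemma}\label{lem:basic}
For every total assignment, the following statements hold.
\begin{enumerate}[(a)]
\item $N$ is closed and $X$ has the Schur property.
\item For every $v\in\eta B_{\LL(E,\HH)}$, the subspace $N_v:=N+(z-v)(E)$ is closed and $\HH/N_v$ has the Schur property.
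\item $q$ is isometric on $W\oplus_1z(E)\oplus_1z'(E)$, and $X$ has density $\kappa$.
\item $X^*$ has the bounded approximation property.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\eta\leq1/(16\cdot56)$, part (a) follows from Lemmas~\ref{lem:ambient}(a) and~\ref{lem:gap}(b). So does (b), using the operator $m+ze\mapsto Um+ve$ on $M\oplus_1z(E)$, whose norm is at most $\eta$. For $x$ in the subspace in (c) and $m\in M$, we have $\|x-m+Um\|\geq\|x\|+(1-\eta)\|m\|$, which proves (c).

For (d), note that $X^*=N^\perp$ is the kernel of the quotient map $\HH^*\to N^*$. Here $\HH^*$ is an $\LL_1$-space \cite{LR} and $N^*$ is isomorphic to $\ell_\infty(\kappa)$. By a theorem of Figiel, Johnson and Pe\l czy\'nski \cite{FJP} (see also \cite{CM}), the kernel of a quotient map from an $\LL_1$-space onto a space with the bounded approximation property has this property too.
\end{proof}

\subsection{The choice of the assignment}
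By Pe\l czy\'nski's theorem \cite{Pe}, an operator from $C$ into a space not containing $c_0$ is weakly compact. In particular,
\begin{equation}\label{eq:Pel}
\text{every operator from $C$ into a Schur space is compact.}
\end{equation}
We shall force certain operators on $E$ to extend to $C$.

\begin{proposition}\label{prop:assignment}
There is a total assignment such that $Rq(z-v)$ is compact for every $v\in\eta B_{\LL(E,\HH)}$ and every $R\in\LL(X,\HH/N_v)$.
\end{proposition}

\begin{proof}
Fix a dense set $D\subseteq Z$ with $|D|\leq\mu$. Let $\varphi\colon D\to\HH$ be any function and let $b\in\Gamma$. We say that a closed subspace $L\subseteq\HH$ \emph{solves} $(\varphi,b)$ if there is $\Psi\in\LL(G_b,\HH/L)$ with
\begin{equation}\label{eq:solve}
\Psi i_b=0\qquad\text{and}\qquad\Psi d=\varphi(d)+L\quad(d\in D).
\end{equation}
Any larger closed subspace then solves $(\varphi,b)$ as well.

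\smallskip\noindent
\underline{Step 1}: \emph{if $L$ solves $(\varphi,b)$, then so does some closed $L_0\subseteq L$ of density at most $\mu$.}
Take a surjective operator $\tau\colon\ell_1(\mu)\to G_b$, and lift $\Psi\tau$ to an operator $\widetilde\Psi\colon\ell_1(\mu)\to\HH$. For $d\in D$, choose $\tilde d\in\tau^{-1}(d)$. Let $L_0$ be the closed span of $\widetilde\Psi\big(\tau^{-1}(i_b(E))\big)$ and the vectors $\widetilde\Psi\tilde d-\varphi(d)$. Then $L_0\subseteq L$, and $L_0$ has density at most $\mu$. As $\widetilde\Psi(\ker\tau)\subseteq L_0$, the operator $\widetilde\Psi$ induces an operator $G_b\to\HH/L_0$, which satisfies \eqref{eq:solve}.

\smallskip\noindent
\underline{Step 2}: \emph{the recursion.}
For an assignment $p$, let $N(p,v)$ be the closed span of the ranges of $z-v$ and of the operators $i_b-p(b)$, $b\in\dom p$. If $p$ is total, this is $N_v$.

Since $\kappa^\mu=\kappa$, we can list all pairs $(v,\varphi)$, with $v\in\eta B_{\LL(E,\HH)}$ and $\varphi\colon D\to\HH$, as $(v_\alpha,\varphi_\alpha)_{\alpha<\kappa}$. We define an increasing chain of assignments $p_\alpha$ with $|\dom p_\alpha|\leq\max\{\mu,|\alpha|\}<\kappa$. Start with $p_0=\varnothing$ and take unions at limit ordinals. Given $p_\alpha$, choose $b_\alpha\in\Gamma\setminus\dom p_\alpha$.

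\emph{Case 1.} Suppose that there is an assignment $p\supseteq p_\alpha$ such that
\[
p(b_\alpha)=0,\qquad|\dom p\setminus\dom p_\alpha|\leq\mu,\qquad N(p,v_\alpha)\text{ solves }(\varphi_\alpha,b_\alpha).
\]
Obtain $p_{\alpha+1}$ from $p$ by changing the value at $b_\alpha$ to $\frac\eta2(z-v_\alpha)$. This does not change $N(p,v_\alpha)$, which contains the range of $z-v_\alpha$. So $N(p_{\alpha+1},v_\alpha)$ solves $(\varphi_\alpha,b_\alpha)$.

\emph{Case 2.} If there is no such $p$, extend $p_\alpha$ by $p_{\alpha+1}(b_\alpha):=0$.

Let $(u_b)_{b\in\Gamma}$ be the union of the $p_\alpha$, extended by zero.

\smallskip\noindent
\underline{Step 3}: \emph{the verification.}
Given $v$ and $R$, choose $\varphi$ with $Rqd=\varphi(d)+N_v$ for $d\in D$. Take $\alpha$ with $(v_\alpha,\varphi_\alpha)=(v,\varphi)$, and put $b:=b_\alpha$. The operator $\Psi_0:=Rq|_{G_b}$ satisfies
\[
\Psi_0i_b=Rqu_b\qquad\text{and}\qquad\Psi_0d=\varphi(d)+N_v\quad(d\in D).
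\]
Suppose that Case 2 occurred at stage $\alpha$. Then $u_b=0$, so $N_v$ solves $(\varphi,b)$. Take $L_0\subseteq N_v$ as in Step 1. Each vector of $N_v$ involves only countably many of the operators $i_{b'}-u_{b'}$. Hence $L_0\subseteq N(p,v)$, where $p$ is the restriction of the total assignment to $\dom p_\alpha\cup\{b\}\cup\Delta$ for some $\Delta$ with $|\Delta|\leq\mu$. This $p$ satisfies the conditions of Case 1, a contradiction.

So Case 1 occurred. Therefore $u_b=\frac\eta2(z-v)$, and there is $\Psi\in\LL(G_b,\HH/N_v)$ satisfying \eqref{eq:solve} with $L=N_v$. The difference $\Psi_0-\Psi$ vanishes on $Z$. By \eqref{eq:cell}, it equals $\Omega\rho_b$ for some $\Omega\in\LL(C,\HH/N_v)$, and
\[
\Omega|_E=(\Psi_0-\Psi)i_b=\tfrac\eta2\,Rq(z-v).
\]
This operator is compact by \eqref{eq:Pel} and Lemma~\ref{lem:basic}(b).
\end{proof}

\subsection{The operators on \texorpdfstring{$X$}{X}}

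\begin{proof}[Proof of Theorem~\ref{thm:few}]
Take the assignment of Proposition~\ref{prop:assignment} and let $T\in\LL(X,X)$. In this proof, we write $z,z'$ for $qz,qz'$, and $A\sim B$ means that $A-B$ is compact.

Let $x\in\LL(E,X)$ with $\|x\|<\eta$. Since $E\equiv\ell_1$, we have $x=qv$ with $\|v\|\leq\eta$, and $\HH/N_v=X/(z-x)(E)$. Apply Proposition~\ref{prop:assignment} to $T$ followed by the quotient map onto this space. It shows that $T(z-x)$ is compact modulo $(z-x)(E)$. A compact operator from $\ell_1$ into a quotient has a compact lifting, and $z-x$ is an isomorphic embedding. Hence there is $V_x\in\LL(E,E)$ with
\begin{equation}\label{eq:Vx}
T(z-x)\sim(z-x)V_x.
\end{equation}
Put $V:=V_0$, so that $Tz\sim zV$.

Suppose in addition that $(e,e')\mapsto ze+xe'$ is an isomorphic embedding of $E\oplus_1E$. Adding \eqref{eq:Vx} for $x$ and for $-x$ gives
\[
2zV\sim z(V_x+V_{-x})+x(V_{-x}-V_x).
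\]
Thus $V_x\sim V_{-x}\sim V$, and \eqref{eq:Vx} yields $Tx\sim xV$. By Lemma~\ref{lem:basic}(c), this applies to $x=\frac\eta2(z'+y)$ whenever $\|y\|\leq1/2$, including $y=0$. By linearity,
\begin{equation}\label{eq:V}
Ty\sim yV\qquad\text{for every }y\in\LL(E,X).
\end{equation}

Along a subsequence, $Ve_n=a+d_n$, where $a\in\ell_1$, $d_n\to0$ coordinatewise, and $d_n(n)$ converges to some $\lambda\in\R$. Within this subsequence, choose $n_1<n_2<\cdots$ inductively so that
\[
\sum_{j<k}|d_{n_k}(n_j)|<\frac1k\qquad\text{and}\qquad\sum_{i\geq n_{k+1}}|d_{n_k}(i)|<\frac1k.
\]
Let $(x_k)$ be any bounded sequence in $X$. Define $y\in\LL(E,X)$ by $ye_{n_k}:=x_k$, and $ye_n:=0$ for all other $n$. Then $yVe_{n_k}=ya+\lambda x_k+o(1)$, so
\[
(T-\lambda\id)x_k=(Ty-yV)e_{n_k}+ya+o(1).
\]
By \eqref{eq:V}, this sequence has a convergent subsequence. As $\lambda$ does not depend on $(x_k)$, the operator $T-\lambda\id$ is compact.
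\end{proof}

\section{Norm-attaining adjoints}\label{sec:norm}

Let $X$ be the space given by Theorem~\ref{thm:few}. We identify
\[
X^*=N^\perp=\{f\in\HH^*\colon f|_M=fU\}.
\]
Fix a map $\gamma\mapsto x_\gamma$ from $\kappa$ onto $B_{\HH}$. For a node $t$ with root $(\gamma,\varnothing)$, put
\[
x_t:=x_\gamma,\qquad y_t:=x_t+2w_t.
\]
Let $\nn{\cdot}$ be the norm on $X$ whose unit ball is the closed absolutely convex hull of $\{qy_t\colon t\in\TT\}$. Since $w_t=0$ at the roots, this ball lies between $B_X$ and $3B_X$. The dual norm satisfies
\[
\|f\|\leq\nn{f}=\sup_{t\in\TT}|f(y_t)|\leq3\|f\|.
\]
The balls $B_X$ and $B_{X^*}$ will continue to refer to the quotient norm. The new norm has the following exact, uncountable form of the Daugavet property.

\begin{proposition}\label{prop:Daugavet}
Let $X_0\subseteq X$ be a separable subspace, and let $f,\phi\in X^*$ with $\nn{f}\leq1$. There is $g\in X^*$ such that
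\[
\nn{g}\leq1,\qquad g|_{X_0}=f|_{X_0},\qquad\nn{g+\phi}=1+\nn{\phi}.
\]
\end{proposition}

For the proof, we need to alter a functional on $W$ while keeping it in $N^\perp$.

\begin{lemma}\label{lem:extension}
Let $S_0\subseteq\HH$ be a separable subspace and let $A_0\subseteq\TT$ be countable. There are a separable subspace $S\supseteq S_0$ and a countable full set $A\supseteq A_0$ such that
\begin{enumerate}[(a)]
\item $x_t\in S$ for every $t\in A$;
\item if $f\in B_{X^*}$ and $h\in B_{W^*}$ agree on $W_A$, then there is $g\in B_{X^*}$ with $g|_W=h$ and $g|_S=f|_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:ambient}(b) to choose, for $n\geq1$, increasing sequences of countable sets $\Delta_n\subseteq\Gamma$, countable full sets $A_n\supseteq A_0$ and separable subspaces $S_n\supseteq S_0$ with two properties. First, $\ell_1(\Delta_n;E)\oplus_1W_{A_n}$ controls $S_{n-1}$. Second, $S_n$ contains $u_b(E)$ for $b\in\Delta_n$ and $x_t$ for $t\in A_n$. Put $\Delta:=\bigcup_n\Delta_n$, $A:=\bigcup_nA_n$ and $S:=\overline{\bigcup_nS_n}$. Then (a) holds, and $L_0:=\ell_1(\Delta;E)\oplus_1W_A$ controls $S$ by \eqref{eq:union}.

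Given $f$ and $h$, consider the weak$^*$ compact convex set
\[
\mathcal C:=\{g\in B_{\HH^*}\colon g|_W=h,\ g|_S=f|_S\}.
\]
Let $g\in B_{\HH^*}$ agree with $f$ on $S$. The functional $(gU,h)$ on $M\oplus_1W$ has norm at most one. It agrees with $f$ on $L_0$, because $gu_b=fu_b=fi_b$ for $b\in\Delta$. Therefore the convex set
\[
\Phi(g):=\{g'\in\mathcal C\colon g'|_M=gU\}
\]
is nonempty. Taking $g=f$ shows in particular that $\mathcal C\neq\varnothing$. The set-valued map $\Phi$ on $\mathcal C$ has a weak$^*$ closed graph and nonempty convex values. By the Kakutani--Fan fixed point theorem \cite{Fan}, there is $g\in\mathcal C$ with $g\in\Phi(g)$. This means that $g|_M=gU$, that is, $g\in X^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Daugavet}]
Choose nodes $s_n$ with $|\phi(y_{s_n})|\to\nn{\phi}$, and a separable subspace $S_0\subseteq\HH$ with $X_0\subseteq\overline{q(S_0)}$. Apply Lemma~\ref{lem:extension} to $S_0$ and $A_0:=\{s_n\colon n\in\N\}$. Since $A$ is countable, for each $n$ there is a group of size $n$ at $s_n$ which is disjoint from $A$. By \eqref{eq:average}, it contains a node $t_n$ with
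\[
|\phi(y_{t_n})|\geq|\phi(y_{s_n})|-4\|\phi\|/n.
\]
Take $\varepsilon_n\in\{-1,1\}$ with $\varepsilon_n\phi(y_{t_n})\geq0$, and put $a_n:=\frac12(\varepsilon_n-f(x_{t_n}))$. As $\|f\|\leq1$, we have $|a_n|\leq1$. Let $h\in B_{W^*}$ be obtained from $f|_W$ by Lemma~\ref{lem:tree}(b), and let $g\in B_{X^*}$ be given by Lemma~\ref{lem:extension}(b). Then $g=f$ on $X_0$.

We check that $|g(y_t)|\leq1$ for every $t$. If the root of $t$ is not in $A$, then $r(t)$ is that root and $t$ lies above no $t_n$. So $g(w_t)=0$ and $|g(y_t)|=|g(x_t)|\leq1$. If the root of $t$ is in $A$, then $x_t\in S$, and so $g(x_t)=f(x_t)$. In this case $g(y_t)=\varepsilon_n$ if $t\geq t_n$, and $g(y_t)=f(y_{r(t)})$ if $t$ lies above no $t_n$. Thus $\nn{g}\leq1$. Finally,
\[
|(g+\phi)(y_{t_n})|=1+|\phi(y_{t_n})|\longrightarrow1+\nn{\phi}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We take the space $(X,\nn{\cdot})$. Its density and property (iii) are given by Lemma~\ref{lem:basic}, since they are isomorphic invariants. By Theorem~\ref{thm:few}, every operator on it has the form $T=\lambda\id+K$ with $K$ compact.

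The operator $K^*$ is weak$^*$-to-norm continuous on bounded sets, so there is $f$ with $\nn{f}=1$ and $\nn{K^*f}=\nn{K}$. If $\lambda=0$, we are done. Otherwise, apply Proposition~\ref{prop:Daugavet} to $f$, to the separable space $X_0:=\overline{K(X)}$ and to $\phi:=K^*f/\lambda$. Since $g=f$ on $X_0$, we have $K^*g=K^*f$. Hence
\[
\nn{T^*g}=|\lambda|\,\nn{g+\phi}=|\lambda|+\nn{K}\geq\nn{T}.
\]
As $\nn{g}\leq1$, this proves both (i) and (ii).
\end{proof}

\begin{remark}
This mechanism is necessarily nonseparable. Let $Y$ be a separable space with the Daugavet property. By Mazur's theorem, some $y\in S_Y$ has a unique norming functional $f$. The operator $T=\id-f\otimes y$ has norm $2$. If $\|T^*g\|=2$ with $g\in B_{Y^*}$, then $|g(y)|=1$, so $g=\pm f$ and $T^*g=0$, which is absurd. Thus $T\notin\NA_1(Y,Y)$.
\end{remark}

\section{Quasi-norm attainment and reflexivity}\label{sec:QNA}

We use the following extension of James' theorem, due to Saint Raymond \cite[Theorem 2.4]{SR}; see also \cite{PT}. \emph{If $\psi\colon X\to\R\cup\{+\infty\}$ is not identically $+\infty$, and $f-\psi$ attains its supremum for every $f\in X^*$, then every sublevel set of $\psi$ is relatively weakly compact.}

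\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume that $X\neq\{0\}$ and fix $y\in S_X$. For $f\in X^*$, put $T_f:=\id+f\otimes y$. By hypothesis, there is $(x_k)\subseteq B_X$ such that $(T_fx_k)$ converges to a vector of norm $\|T_f\|$. The sequence $x_k=T_fx_k-f(x_k)y$ has a convergent subsequence, so $T_f$ attains its norm.

Define $\psi:=+\infty$ outside $B_X$, and
\[
\psi(w):=\inf\{-g(x)\colon x\in B_X,\ g\in B_{X^*},\ g(y)x=w\}\qquad(w\in B_X).
\]
The set on the right is nonempty, as we may take $x=w$ and $g(y)=1$. Hence $|\psi|\leq1$ on $B_X$. For every $f\in X^*$,
\[
\sup_{w\in X}\big(f(w)-\psi(w)\big)=\sup_{x\in B_X,\,g\in B_{X^*}}\big(g(y)f(x)+g(x)\big)=\|T_f\|.
\]
The second supremum is attained at some pair $(x,g)$, so the first is attained at $w=g(y)x$. It follows that $B_X=\{\psi\leq1\}$ is relatively weakly compact, and $X$ is reflexive. Then $T(B_X)$ is closed for every operator $T$ on $X$, whence $\NA(X,X)=\QNA(X,X)=\LL(X,X)$.
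\end{proof}

\end{document}
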